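\documentclass{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\N{{\mathbb Z}_{\geq 0}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\g{{\mathfrak g}}
\def\B{{\mathcal B}}
\def\ii{{\bf i}}
\def\li{{\mathcal L}_{\bf i}}
\def\ki{\kappa_{\bf i}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{Tight monomials and cluster type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lusztig attached a cone of monomials in $U_q(\g)^-$ to each reduced word, and
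asked when these monomials are tight (belong to the canonical basis) or
semi-tight (are integer combinations of it). We determine the cones for which
this holds, for every reduced word of a semisimple Lie algebra or of a
symmetric Kac-Moody algebra. For the longest element, all the monomials are
tight exactly when the Coxeter number is at most $5$, and semi-tight exactly
when it is at most $6$. In the symmetric case they are tight, resp.\
semi-tight, exactly when the quivers of the associated cluster algebra have at
most one, resp.\ two, arrows between any two vertices. We deduce that tightness
is equivalent to the Berenstein-Zelevinsky conjecture for the same word. As an
application, we give a closed formula for every canonical basis element in the
tight symmetric cases, including type $A_4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\g$ be a symmetrisable Kac-Moody algebra, and let $\B$ be the canonical
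basis of the negative part $U^-$ of $U_q(\g)$. The simplest candidates for
elements of $\B$ are the monomials
$$F^{(a)}=F_{i_1}^{(a_1)}F_{i_2}^{(a_2)}\cdots F_{i_N}^{(a_N)}$$
in the divided powers of the generators. A monomial is called \emph{tight} if
it lies in $\B$, and \emph{semi-tight} if it lies in the $\Z$-span of $\B$.
Lusztig~\cite[\S16]{lusztig2} associated to a reduced word
$\ii=(i_1,\ldots,i_N)$ a cone $\li$ of exponents, and asked under what
circumstances the corresponding monomials are tight or semi-tight. We call the
cone itself tight, resp.\ semi-tight, if all of its monomials are.

The cones are known to be tight in types $A_1$, $A_2$, $A_3$~\cite{lusztig2},
$A_4$~\cite{marsh} and $B_2$~\cite{xiB}. Reineke~\cite{reineke} and Xi found
non-tight monomials in type $A$ of higher rank (see the account
in~\cite{cmm}), and B\'edard~\cite{bedard} studied examples in types $D_4$,
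$A_5$ and affine $A_1$. A single monomial can be tested by means of a quadratic
form introduced by Lusztig; see~\cite{reineke} and~\cite{dengdu}. Recently,
R\"ohrich~\cite{rohrich} has given a sufficient condition for a point of $\li$
to be tight, in connection with imaginary vectors.

There is a parallel question for the dual canonical basis $\B^*$. Berenstein
and Zelevinsky~\cite{bz} conjectured that the product of two $q$-commuting
elements of $\B^*$ lies in $\B^*$ up to a power of $q$. Leclerc~\cite{leclerc}
disproved this by exhibiting \emph{imaginary} elements, whose squares do not
have this property; the other elements are called \emph{real}. A link between
the two questions appears in the work of Caldero, Marsh and
Morier-Genoud~\cite{cmm}, who proved that, for the longest element $w_0$, the
cone $\li$ is the set of string parameters of a multiplicative family in
$\B^*$.

Our main result is the classification of the tight and the semi-tight Lusztig
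cones. Suppose first that $\g$ is simple, with Coxeter number $h$, and that
$\ii$ is any reduced word for $w_0$. We show that $\li$ is tight if and only if
$h\leq 5$, and semi-tight if and only if $h\leq 6$
(Theorem~\ref{longest}). Suppose next that $\g$ is any symmetric Kac-Moody
algebra and that $\ii$ is any reduced word. Let $\mu(\ii)$ be the supremum of
the number of arrows joining two vertices, over all quivers of the cluster
algebra attached to $\ii$. We show that $\li$ is tight if and only if
$\mu(\ii)\leq 1$, and semi-tight if and only if $\mu(\ii)\leq 2$
(Theorem~\ref{main}). By unfolding, this also settles every reduced word in
types $B$, $C$, $F$ and $G$. For non-symmetric algebras of infinite type we
obtain a numerical criterion (Proposition~\ref{criterion}), but we do not
translate it into cluster terms.

In the symmetric case we also explain the failures: all the terms in the
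expansion of a monomial from $\li$, with at most one exception, are dual to
imaginary elements. It follows that Lusztig's question and the
Berenstein-Zelevinsky conjecture have the same answer, word by word
(Theorem~\ref{equivalence}). When this answer is positive, every element of
$\B$ in the span of the $F^{(a)}$ is given by an explicit sum of monomials
(Theorem~\ref{formula}). Formulae of this kind were obtained by Xi in types
$A_3$~\cite{xiA} and $B_2$~\cite{xiB}, and by Hu, Ye and Yue for part of the
basis in type $A_4$~\cite{hyy,hy}.

The paper is organised as follows. Section 2 fixes the notation. In Section 3,
we reduce Lusztig's quadratic form to a form $\ki$ which counts crossings of
chords, and in Section 4 we use it to treat the longest element. In Section 5,
we recognise $\ki$ in a quantum Donaldson-Thomas series, and deduce from a
positivity theorem of Davison and Mandel that the conditions on $\mu(\ii)$ are
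necessary. In Section 6, we prove that they are sufficient, by comparing $\ki$
with the dimensions of module varieties of a Jacobian algebra. Section 7
contains the applications to $\B^*$ and the closed formula.

\section{Notation and preliminaries.}
\subsection{}
Let $(a_{ij})_{1\leq i,j\leq n}$ be the Cartan matrix of $\g$. We denote by
$\alpha_i$ the simple roots, by $\varpi_i$ the fundamental weights, by $s_i$
the simple reflections and by $\langle\,,\,\rangle$ the invariant form, so that
$\langle\alpha_i,\alpha_j\rangle=d_ia_{ij}$ for positive integers $d_i$. If
$\g$ is symmetric we take $d_i=1$. Set $\rho=\sum_i\varpi_i$, $q_i=q^{d_i}$ and
$(m)_i=\prod_{k=1}^m(1-q_i^{2k})$.

Let $(\,,\,)$ be the bilinear form on $U^-$ of~\cite[1.2.3]{lusztig1}, with
$q=v^{-1}$. The elements of $\B$ and the monomials are fixed by the bar
involution, each monomial lies in the $\Z[q^{\pm1}]$-span of $\B$, and
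by~\cite[14.2.3]{lusztig1}
\begin{equation}\label{orthonormal}
(b,b')\in\delta_{bb'}+q\Z[[q]],\qquad b,b'\in\B.
\end{equation}
We write $\B^*=\{b^*\}$ for the dual basis. Thus $(b^*,x)$ is the coefficient
of $b$ in $x$.

\subsection{}
Let $\ii=(i_1,\ldots,i_N)$ be any word, and let $e_1,\ldots,e_N$ be the natural
basis of $\Z^N$. Define a skew-symmetric form on $\Z^N$ by
$$\omega(e_r,e_s)=\tfrac12\langle\alpha_{i_r},\alpha_{i_s}\rangle,\qquad r<s.$$
A \emph{chord} of colour $i$ is a segment $I=[r,s]$ with $r<s$ and $i_r=i_s=i$.
We identify it with the vector $e_r-e_s$, and set $d_I=d_i$. It is \emph{short}
if the letter $i$ does not occur strictly between $r$ and $s$. Every chord is a
sum of short chords. Let $\chi_I(t)$ be $1$ if $r<t<s$, $\frac12$ if
$t\in\{r,s\}$, and $0$ otherwise. Then
\begin{equation}\label{omegaIa}
\omega(I,a)=\sum_t\chi_I(t)\langle\alpha_i,\alpha_{i_t}\rangle a_t,\qquad
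a\in\Z^N.
\end{equation}
We order chords lexicographically, and say that $[r,s]<[r',s']$ \emph{cross} if
$r<r'<s<s'$. For chords $I<J$ of colours $i$, $j$, formula~\eqref{omegaIa}
gives
\begin{equation}\label{omegaIJ}
\omega(I,J)=\left\{\begin{array}{cl}
\langle\alpha_i,\alpha_j\rangle & \mbox{if $I$ and $J$ cross,}\\
d_i & \mbox{if $I$ and $J$ have a common endpoint,}\\
0 & \mbox{otherwise.}
\end{array}\right.
\end{equation}

\subsection{}\label{extremal}
Suppose that $\ii$ is a reduced word for an element $w$ of the Weyl group.
By~\eqref{omegaIa}, the Lusztig cone of~\cite{lusztig2} and~\cite{cmm} is
$$\li=\{a\in\N^N\,:\,\omega(I,a)\leq 0\mbox{ for all short chords }I\}.$$
The inequalities then hold for all chords. We call $a\in\li$ \emph{regular} if
they are all strict.

For a dominant weight $\lambda$, put $\lambda_k=s_{i_k}\cdots s_{i_1}\lambda$,
and define $v(\lambda)=(v_1,\ldots,v_N)$ by
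$\lambda_{k-1}-\lambda_k=v_k\alpha_{i_k}$. As $\ii$ is reduced, the $v_k$ are
nonnegative, and are at least $p$ if $\lambda=p\rho$. As observed
in~\cite[\S8]{cmm},
\begin{equation}\label{frozen}
\omega(I,v(\lambda))=0\quad\mbox{for every chord }I.
\end{equation}
Indeed, if $I=[r,s]$ has colour $i$, then
$\sum_t\chi_I(t)v_t\alpha_{i_t}=\frac12(\lambda_{r-1}+\lambda_r)
-\frac12(\lambda_{s-1}+\lambda_s)$ is fixed by $s_i$. In particular,
$v(\lambda)\in\li$. By the quantum Verma identities~\cite[39.3.7]{lusztig1},
the element $F^{(v(\lambda))}$ of $U^-$ is unchanged by braid moves, so it
depends only on $w$ and $\lambda$.

\section{The chord form.}
In this section, $\g$ is symmetrisable and $\ii$ is a reduced word for $w$.

\subsection{}
We first recall the criterion of Lusztig~\cite{lusztig2},
Reineke~\cite{reineke} and Deng-Du~\cite{dengdu}. For $a\in\N^N$, let
${\mathcal M}(a)$ be the set of $N\times N$ matrices $M$ over $\N$ such that
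the $t$th row and the $t$th column have sum $a_t$ for all $t$, and $M_{rs}=0$
unless $i_r=i_s$. Set
\begin{multline*}
\deg M=-\sum_{r<r',\,s>s'}\langle\alpha_{i_r},\alpha_{i_{r'}}\rangle
M_{rs}M_{r's'}\\
-\sum_{r,\,s<s'}d_{i_r}M_{rs}M_{rs'}-\sum_{s,\,r<r'}d_{i_s}M_{rs}M_{r's}.
\end{multline*}

\begin{lemma}\label{norm}
The monomial $F^{(a)}$ is semi-tight if and only if $\deg M\geq0$ for all
$M\in{\mathcal M}(a)$. It is tight if and only if $\deg M>0$ for all
non-diagonal $M\in{\mathcal M}(a)$.
\end{lemma}
\begin{proof}
The defining property of the form and~\cite[1.4.2, 1.4.4]{lusztig1} give
$$(F^{(a)},F^{(a)})=\sum_{M\in{\mathcal M}(a)}q^{\deg M}
\prod_{r,s}(M_{rs})_{i_r}^{-1}.$$
There is no cancellation on the right, and the diagonal matrix has degree $0$.
Write $F^{(a)}=\sum c_bb$, and let $e\geq0$ be the largest degree of the
bar-invariant Laurent polynomials $c_b$. By~\eqref{orthonormal}, the lowest
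term of the left hand side is $q^{-2e}$ times the sum of the squares of the
coefficients of $q^{-e}$ in the $c_b$. This proves the lemma, with $\pm\B$ in
place of $\B$.

For the sign, note that the condition on degrees is inherited by
$b'=F_{i_2}^{(a_2)}\cdots F_{i_N}^{(a_N)}$, so that $b'\in\B$ by induction on
$N$. The coefficient of $\tilde f_{i_1}^{a_1}b'$ in $F_{i_1}^{(a_1)}b'$ is a
Gaussian binomial coefficient~\cite[\S3.1]{kashiwara}, so the sign is $+$.
\end{proof}

\subsection{}
The following definition makes sense for any word, reduced or not.

\begin{definition}
A \emph{chord diagram} is a family $m=(m_I)$ of nonnegative integers indexed by
the chords. The \emph{chord form} is
$$\ki(m)=\sum_Id_Im_I^2+\sum_{I<J}\omega(I,J)m_Im_J.$$
It is \emph{weakly positive}, resp.\ \emph{weakly nonnegative}, if it is
positive, resp.\ nonnegative, on all nonzero chord diagrams.
\end{definition}

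A matrix $M\in{\mathcal M}(a)$ gives two chord diagrams, $m_{[r,s]}=M_{rs}$ and
$m'_{[r,s]}=M_{sr}$. The linear term in the next formula is the one from which
Lusztig obtained his cone. What matters for us is that $m$ and $m'$ do not
interact.

\begin{lemma}\label{degree}
We have
$\displaystyle\deg M=\ki(m)+\ki(m')-\sum_I(m_I+m'_I)\,\omega(I,a)$.
\end{lemma}
\begin{proof}
Let $\epsilon_{rt}\in\{0,\pm1\}$ be the sign of $t-r$. On the span of the
matrix units $E_{rs}$ with $i_r=i_s$, define a symmetric bilinear form by
$$H(E_{rs},E_{r's'})=\tfrac14\langle\alpha_{i_r},\alpha_{i_{r'}}\rangle
(\epsilon_{rr'}\epsilon_{ss'}+\delta_{rr'}\delta_{ss'}-1).$$
Then $\deg M=H(M,M)$. The form $H$ vanishes on pairs of diagonal matrices, and
for a chord $I=[r,s]$ of colour $i$ we have
$$H(E_{rs},E_{tt})=H(E_{sr},E_{tt})=
-\tfrac12\langle\alpha_i,\alpha_{i_t}\rangle\chi_I(t).$$
Put $U_I=E_{rs}-\frac12(E_{rr}+E_{ss})$, and let $U'_I$ be its transpose. The
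conditions on the row and column sums give
$$M=D+\sum_Im_IU_I+\sum_Im'_IU'_I,\qquad D={\rm diag}(a_1,\ldots,a_N).$$
By~\eqref{omegaIa}, $2H(D,U_I)=2H(D,U'_I)=-\omega(I,a)$. If $J=[r',s']$ has
colour $j$, then
\begin{align*}
H(U_I,U'_J)&=\tfrac14\langle\alpha_i,\alpha_j\rangle
(\epsilon_{rs'}\epsilon_{sr'}-1+\chi),\\
H(U_I,U_J)=H(U'_I,U'_J)&=\tfrac14\langle\alpha_i,\alpha_j\rangle
(\epsilon_{rr'}\epsilon_{ss'}+\delta_{IJ}-1+\chi),
\end{align*}
where $\chi=\chi_I(r')+\chi_I(s')+\chi_J(r)+\chi_J(s)$. According as the two
segments are disjoint, meet in one point or overlap, we have $\chi=0,1,2$ and
$\epsilon_{rs'}\epsilon_{sr'}=1,0,-1$. Hence $H(U_I,U'_J)=0$. The bracket in
the second line is $2$ if the chords are equal or cross, $1$ if they have
exactly one common endpoint, and $0$ otherwise. So $H(U_I,U_I)=d_I$, and
$2H(U_I,U_J)=\omega(I,J)$ for $I<J$ by~\eqref{omegaIJ}. The lemma follows.
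\end{proof}

\begin{proposition}\label{criterion}
\begin{enumerate}
\item[(i)] The cone $\li$ is tight, resp.\ semi-tight, if and only if $\ki$ is
weakly positive, resp.\ weakly nonnegative.
\item[(ii)] These two properties depend only on $w$.
\item[(iii)] If $\li$ is semi-tight, then $F^{(a)}$ is tight for every regular
$a\in\li$.
\item[(iv)] If $\li$ is not semi-tight, then there is a nonempty open set
${\mathcal O}\subset\R^N$ such that every integral point $a$ of
$\R_{\geq1}{\mathcal O}$ is a regular point of $\li$ for which $F^{(a)}$ is not
semi-tight.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemmas~\ref{norm} and~\ref{degree}, the conditions in (i) are sufficient,
and weak nonnegativity implies the conclusion of (iii). Conversely, let
$m\neq0$ be a chord diagram and $|m|=\sum m_I$. If all $a_t\geq|m|$, then
${\mathcal M}(a)$ contains a symmetric matrix with $m'=m$, of degree
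\begin{equation}\label{symmetric}
2\ki(m)-2\sum_Im_I\,\omega(I,a).
\end{equation}
For $a=v(|m|\rho)$ this is $2\ki(m)$, by~\eqref{frozen}. So if all the
$F^{(v(\lambda))}$ are tight, resp.\ semi-tight, then $\ki$ is weakly positive,
resp.\ weakly nonnegative. This proves (i) and (iii), and also (ii),
by~\S\ref{extremal}.

For (iv), fix $m$ with $\ki(m)<0$. Let ${\mathcal O}$ be defined by the
conditions $a_t>2|m|$ for all $t$, $\omega(I,a)<0$ for all $I$, and
$\sum m_I\omega(I,a)>\ki(m)$. The linear forms $\omega(I,\cdot)$, for $I$
short, are in echelon form and hence independent. So ${\mathcal O}$ contains
points close to $v(3|m|\rho)$. If $a\in\theta{\mathcal O}$ with $\theta\geq1$,
then~\eqref{symmetric}, applied to $\lceil\theta\rceil m$, gives a matrix of
negative degree.
\end{proof}

\section{The longest element.}
For $x,y\in\R^3$, set
$$P(x)=\sum_{k\leq l}x_kx_l,\qquad B(x,y)=\sum_{k\neq l}x_ky_l.$$

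\begin{lemma}\label{hexagon}
If $x$ and $y$ have nonnegative entries, then
$\sqrt3\,B(x,y)\leq2\sqrt{P(x)P(y)}$. Equality holds for $x=(1,0,0)$,
$y=(0,1,1)$.
\end{lemma}
\begin{proof}
By homogeneity, it is enough to show that $P(x)+P(y)\geq\sqrt3\,B(x,y)$. We
cannot have $x_jy_k>x_ly_l$ for all six permutations $(j,k,l)$ of $(1,2,3)$,
since the two sides have the same product. So we may assume that
$x_1y_2\leq x_3y_3$. With $\zeta=e^{\sqrt{-1}\pi/6}$, put
$$\xi=x_1+x_2\zeta^2+x_3\zeta^4,\qquad\eta=y_3\zeta+y_1\zeta^3+y_2\zeta^5.$$
Then $|\xi|^2=P(x)-2x_1x_3$, $|\eta|^2=P(y)-2y_2y_3$ and
$2\,{\rm Re}(\xi\bar\eta)=\sqrt3(B(x,y)-2x_1y_2)$. Hence
$$P(x)+P(y)-\sqrt3\,B(x,y)=|\xi-\eta|^2+2(x_1x_3+y_2y_3-\sqrt3\,x_1y_2).$$
This is nonnegative, because
$x_1x_3+y_2y_3\geq2\sqrt{x_1y_2x_3y_3}\geq2x_1y_2$. The case of equality is
immediate.
\end{proof}

\begin{theorem}\label{longest}
Let $\g$ be simple and finite dimensional, with Coxeter number $h$, and let
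$\ii$ be any reduced word for $w_0$.
\begin{enumerate}
\item[(i)] If $h\leq5$ (types $A_1$, $A_2$, $A_3$, $A_4$, $B_2$), then $\li$ is
tight.
\item[(ii)] If $h=6$ (types $A_5$, $B_3$, $C_3$, $D_4$, $G_2$), then $\li$ is
semi-tight but not tight, and all its regular points give tight monomials.
\item[(iii)] If $h\geq7$, then $\li$ is not semi-tight, and has regular points
whose monomials are not semi-tight.
\end{enumerate}
\end{theorem}
\begin{proof}
Split the vertices of the Dynkin diagram into two sets $S_0$, $S_1$, each
without edges, and let ${\bf c}_0$, ${\bf c}_1$ be words listing them. Let
${\bf j}_p={\bf c}_0{\bf c}_1{\bf c}_0\cdots$ be the alternating word with $p$
blocks. It is well known that ${\bf j}_h$ is a reduced word for $w_0$. It is
also known that the matrix with zero diagonal and off-diagonal entries
$\sqrt{a_{ij}a_{ji}}$ has largest eigenvalue $2\cos(\pi/h)$, and that this
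eigenvalue is simple, with a positive eigenvector. By
Proposition~\ref{criterion}, it is enough to study the chord form of
${\bf j}_h$.

Let $\kappa$ be the chord form of ${\bf j}_6$. Each colour $i$ has three
chords. Labelling endpoints by the number of their block, we list them as
$[3,5],[1,5],[1,3]$ if $i\in S_0$, and as $[2,6],[2,4],[4,6]$ if $i\in S_1$.
The $k$th chord of the first list crosses the $l$th chord of the second exactly
when $k\neq l$. So, if $x^i\in\R_{\geq0}^3$ records the multiplicities in
colour $i$,
$$\kappa=\sum_id_iP(x^i)+\sum_{i<j}\langle\alpha_i,\alpha_j\rangle
B(x^i,x^j).$$
Put $u_i=\sqrt{d_iP(x^i)}$. Since
$\langle\alpha_i,\alpha_j\rangle=-\sqrt{d_id_ja_{ij}a_{ji}}$ for $i\neq j$,
Lemma~\ref{hexagon} gives
$$\kappa\;\geq\;\sum_iu_i^2-\frac2{\sqrt3}\sum_{i<j}\sqrt{a_{ij}a_{ji}}\,u_iu_j
\;\geq\;\Big(1-\frac{\cos(\pi/h)}{\cos(\pi/6)}\Big)\sum_iu_i^2.$$
Both are equalities when $x^i=t_i(1,0,0)$ for $i\in S_0$, $x^i=t_i(0,1,1)$ for
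$i\in S_1$, and the $t_i>0$ are such that $u$ is the above eigenvector.

If $h\leq5$, then $\kappa$ is weakly positive, and so is the chord form of the
prefix ${\bf j}_h$. If $h=6$, then $\kappa$ is weakly nonnegative. As a form in
the $t_i$ it is rational and positive semidefinite, with kernel spanned by a
positive vector, so it vanishes on a nonzero chord diagram. If $h\geq7$, then
$\kappa$ is negative for some positive real $t_i$, hence for some positive
integers $t_i$, and ${\bf j}_6$ is a prefix of ${\bf j}_h$.
\end{proof}

\section{Mutation and Donaldson-Thomas series.}
From now on, except in Remark~\ref{folding} and the final example, $\g$ is
symmetric. We fix a reduced word $\ii$ for $w$.

\subsection{}
Let $\Delta_\ii$ be the set of short chords. It is a basis of a sublattice $K$
of $\Z^N$ on which $\omega$ is integral. The \emph{quiver} of a basis $\Delta$
of $K$ has vertex set $\Delta$, and $\omega(\gamma,\gamma')$ arrows
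$\gamma'\to\gamma$ whenever this number is positive. The \emph{mutation} of
$\Delta$ at $\gamma\in\Delta$ is the basis obtained by the substitution
$$\gamma\mapsto-\gamma,\qquad
\gamma'\mapsto\gamma'+\max(\omega(\gamma,\gamma'),0)\,\gamma\quad
(\gamma'\neq\gamma).$$
On quivers, this is the mutation of Fomin and Zelevinsky.

The quiver $Q_\ii$ of $\Delta_\ii$ is the mutable part of the usual quiver of
$\ii$; see~\cite{birs} and~\cite{gls1}. Let $\mu(\ii)$ be the supremum of the
number of arrows between two vertices, over all quivers mutation equivalent to
$Q_\ii$ (zero if there are no arrows). By~\cite{fz}, $\mu(\ii)\leq1$ if and
only if the cluster algebra is of finite type.

A \emph{green sequence} from a basis $\Delta_0$ is a sequence
$\gamma_1,\ldots,\gamma_r$ of nonnegative combinations of $\Delta_0$ such that
$\gamma_j\in\Delta_{j-1}$, where $\Delta_j$ is the mutation of $\Delta_{j-1}$
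at $\gamma_j$. It is \emph{maximal} if $\Delta_r=-\Delta_0$. The mutation
sequence in the next lemma occurs in~\cite[\S13]{gls1} and~\cite{sw}. We need
its vectors, so we include the verification.

\begin{lemma}\label{green}
The chords, in lexicographic order, form a maximal green sequence from
$\Delta_\ii$.
\end{lemma}
\begin{proof}
Consider a colour, with positions $p_1<\cdots<p_l$, of which $u$ are smaller
than $k$. We claim that after the mutations at all chords starting before $k$,
the basis vectors of this colour are
$$[p_j,p_{j+1}]\ \ (u<j<l),\qquad-[p_j,p_{j+1}]\ \ (j<u),\qquad
-[p_u,p_l]\ \ (\mbox{if }0<u<l).$$
This holds for $k=1$, and the case $k=N+1$ gives the lemma.

Assume the claim for $k$, and let $\gamma$ be a chord starting at $k$. A basis
vector $\gamma'$ of another colour is either a chord $J>\gamma$ or the opposite
of a chord $J<\gamma$. In both cases $\omega(\gamma,\gamma')\leq0$
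by~\eqref{omegaIJ}, so $\gamma'$ is unchanged by mutation at $\gamma$. In the
colour of $k=p_{u+1}$, we mutate at $\gamma=[k,p_j]$ for $j=u+2,\ldots,l$. By
induction on $j$ and~\eqref{omegaIJ}, the effect of this step, apart from
$\gamma\mapsto-\gamma$, is
\begin{align*}
[p_j,p_{j+1}]&\mapsto[k,p_{j+1}]&&\mbox{if }j<l,\\
-[k,p_{j-1}]&\mapsto[p_{j-1},p_j]&&\mbox{if }j>u+2,\\
-[p_u,p_l]&\mapsto-[p_u,k]&&\mbox{if }j=l\mbox{ and }u>0.
\end{align*}
This gives the claim for $k+1$.
\end{proof}

\subsection{}
Let ${\mathcal T}$ be the quantum torus over $\Q(q^{1/2})$ with basis $T^a$,
$a\in\Z^N$, and product $T^aT^{a'}=q^{\omega(a,a')}T^{a+a'}$. Set
$$\Psi(Y)=\prod_{k\geq0}(1+q^{2k+1}Y)=
\sum_{m\geq0}\frac{q^{m^2}Y^m}{(1-q^2)\cdots(1-q^{2m})}.$$
We use the following consequence of the work of Davison and Mandel.

\begin{theorem}\cite[\S\S2, 4]{dm}\label{DT}
To every basis $\Delta_0$ of $K$ one can attach a series $\E_{\Delta_0}$ in the
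$T^\nu$, $\nu\in\N\Delta_0$, with constant term $1$, such that for every green
sequence $\gamma_1,\ldots,\gamma_r$ from $\Delta_0$:
\begin{enumerate}
\item[(i)] $\E_{\Delta_0}=\Psi(T^{\gamma_1})\cdots\Psi(T^{\gamma_r})\,\E'$,
where the coefficients of $\E'$ lie in $\N((q))$;
\item[(ii)] if the sequence is maximal, then $\E'=1$;
\item[(iii)] if $r=1$, then $\E_{\Delta_1}=\E'\,\Psi(T^{-\gamma_1})$.
\end{enumerate}
\end{theorem}

Let us indicate how this is read off from~\cite{dm}. The series $\E_{\Delta_0}$
is the path-ordered product from the positive to the negative chamber of the
quantum cluster scattering diagram, normalised so that an initial wall
contributes $\Psi$. A green sequence is a gallery of chambers, and $\E'$ is the
product along a generic segment from the last of them to the negative chamber.
This segment crosses all walls in the same direction. The positivity theorem
of~\cite{dm} says that each wall then contributes a product of factors
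$1+q^{2k+1}T^\nu$ and $(1-q^{2k}T^\nu)^{-1}$, $k\in\Z$. Part (iii) expresses
the mutation invariance of the diagram. Parts (ii) and (iii) go back to
Kontsevich-Soibelman~\cite{ks} and Keller~\cite{keller}.

The next argument is related to the mutation invariance of the trace of the
monodromy in~\cite{cnv}.

\begin{proposition}\label{necessary}
If a quiver mutation equivalent to $Q_\ii$ has $p$ arrows between two vertices,
then $\ki(m)\leq2-p$ for some nonzero chord diagram $m$.
\end{proposition}
\begin{proof}
Let $\delta(\Delta)$ be the infimum of the orders in $q$ of the coefficients of
the $T^\nu$, $\nu\neq0$, in $\E_\Delta$. By Lemma~\ref{green} and
Theorem~\ref{DT}(ii), $\E_{\Delta_\ii}$ is the ordered product of the
$\Psi(T^I)$ over all chords. Expanding it, a chord diagram $m$ contributes to
the coefficient of $T^{\sum m_II}$ a series of order $\ki(m)$ with nonnegative
coefficients. Therefore
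$$\delta(\Delta_\ii)=\inf_{m\neq0}\ki(m).$$

Next, let $\Delta'$ be the mutation of a basis $\Delta$ at $\gamma$. Then
$\E_\Delta=\Psi(T^\gamma)\E'$ and $\E_{\Delta'}=\E'\Psi(T^{-\gamma})$, where
$\E'=\sum f_\nu T^\nu$ with $f_\nu\in\N((q))$. Neither product involves any
cancellation. In both of them, the term indexed by $\nu$ and by the power $k$
in $\Psi$ has order
$$k^2+k\,\omega(\gamma,\nu)+{\rm ord}\,f_\nu.$$
Both products have constant term $1$, so only $(\nu,k)=(0,0)$ contributes to
it. Hence $\delta(\Delta)=\delta(\Delta')$.

Finally, suppose that $\Delta$ contains $\gamma_1$, $\gamma_2$ with
$\omega(\gamma_1,\gamma_2)=-p$. Then $\gamma_1,\gamma_2$ is a green sequence
from $\Delta$. The coefficient of $T^{\gamma_1+\gamma_2}$ in
$\Psi(T^{\gamma_1})\Psi(T^{\gamma_2})$ has order $2-p$, so
$\delta(\Delta)\leq2-p$ by Theorem~\ref{DT}(i).
\end{proof}

\section{Lusztig cones and Jacobian algebras.}
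We prove the converse of Proposition~\ref{necessary} by a variant of the
dimension argument of Tits.

\subsection{}
The quiver $Q_\ii$ has two kinds of arrows. There is a \emph{horizontal} arrow
$[s,t]\to[r,s]$ between consecutive short chords of the same colour. If $v<z$
are crossing short chords of colours $i$, $j$, there is an \emph{inclined}
arrow $v\to z$ for each of the $-a_{ij}$ edges joining $i$ and $j$ in the
Dynkin graph. Note that a vertex has at most two neighbours of any given
colour. We call a cycle \emph{standard} if it has the form
$$v_0\to v_1\to\cdots\to v_p\to z\to v_0,$$
where the last two arrows are inclined and the others are horizontal.

Orient the Dynkin graph. Let $W$ be the signed sum of the standard cycles whose
two inclined arrows belong to the same edge, the sign being $+$ or $-$
according as the colour of $z$ is the head or the tail of this edge. Buan,
Iyama, Reiten and Smith~\cite[\S6]{birs} proved that the potential $W$ is
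rigid, hence nondegenerate~\cite{dwz}, and that its Jacobian algebra $J_\ii$
over $\C$ is finite dimensional.

\begin{lemma}\label{cycles}
If a full subquiver of $Q_\ii$ is an oriented cycle, possibly with multiple
arrows, then this cycle is standard.
\end{lemma}
\begin{proof}
Let $v_0$ be its vertex with the largest right endpoint. Inclined arrows
increase the right endpoint, so the cycle starts with horizontal arrows
$v_0\to\cdots\to v_p$, $p\geq1$, followed by an inclined arrow $v_p\to z$. The
right endpoint of $z$ lies inside some $v_j$ with $j<p$, so there is an arrow
$z\to v_j$. As the subquiver is full, $j=0$.
\end{proof}

\begin{lemma}\label{tame}
If $\mu(\ii)\leq1$, then $J_\ii$ has finite representation type. If
$\mu(\ii)\leq2$, then $J_\ii$ is tame.
\end{lemma}
\begin{proof}
In the first case, $Q_\ii$ is mutation equivalent to a union of Dynkin
quivers~\cite{fz}, and mutation induces bijections on indecomposable decorated
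representations~\cite[\S10]{dwz}.

In the second case, each component of $Q_\ii$ has a finite mutation class.
Geiss, Labardini-Fragoso and Schr\"oer~\cite{glas} proved that every
nondegenerate potential on a connected quiver with finite mutation class has a
tame Jacobian algebra, unless the quiver is a Kronecker quiver with at least
three arrows or is mutation equivalent to one of four quivers $T_1$, $T_2$,
$X_6$, $X_7$. We must exclude these four classes.

By Lemma~\ref{cycles}, the multiplicities in an oriented triangle of $Q_\ii$
are of the form $(1,p,p)$. The quivers $T_1$ and $T_2$ are alone in their
mutation classes, and contain oriented triangles with multiplicities $(2,2,2)$
and $(1,1,2)$ respectively. So they do not occur.

The quiver $X_7$ consists of three triangles $0\to k\rightrightarrows k+1\to0$,
$k=1,3,5$, and $X_6$ is obtained by deleting the vertex $6$. By~\cite{do},
their classes contain two and five quivers. Up to reversing all arrows, these
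are $X_6$, $X_7$, their mutations at $0$, and the quiver $X$ obtained from
$X_6$ by mutating at $0$ and then at $5$. The first two contain oriented
triangles with multiplicities $(1,1,2)$. In the next two,
$1\to2\to3\to4\to1$ is a full subquiver, all of whose vertices are neighbours
of $0$. By Lemma~\ref{cycles}, three of them would have the same colour, which
is impossible. In $X$, any two of the three arrows $2\to3$, $4\to1$, $0\to5$
are opposite sides of a full oriented square. By Lemma~\ref{cycles}, exactly
one of any two of them would be horizontal, which is also impossible.
\end{proof}

\subsection{}
For a dimension vector $\nu\in\N\Delta_\ii$, let ${\rm Rep}_\nu$ be the variety
of $J_\ii$-modules of dimension $\nu$, and let $G_\nu$ be the product of
general linear groups acting on it.

\begin{lemma}\label{dimension}
Let $m$ be a chord diagram and $\nu=\sum m_II$. Then
$$\dim{\rm Rep}_\nu\geq\dim G_\nu-\ki(m).$$
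\end{lemma}
\begin{proof}
Write $v\subset I$ if $v$ is a short chord contained in $I$ and of the same
colour. Put $V_v=\bigoplus_{I\supset v}\C^{m_I}$. Let a horizontal arrow
$v\to v'$ act as the identity on the summands with $I\supset v,v'$, and as zero
on the others. This defines a representation $V$ of the horizontal subquiver,
which is a sum of interval modules. For two distinct intervals of the same
colour, the spaces ${\rm Hom}$ and ${\rm Ext}^1$, taken in both directions,
have total dimension $2$ if the chords cross, $1$ if they have a common
endpoint, and $0$ otherwise.

Let $S$ be the vector space of families $\phi$ of linear maps
$\phi^e_{JI}:\C^{m_I}\to\C^{m_J}$, where $I<J$ are crossing chords and $e$ is
an edge joining their colours. By~\eqref{omegaIJ},
\begin{equation}\label{count}
\ki(m)=\dim{\rm End}(V)+\dim{\rm Ext}^1(V,V)-\dim S.
\end{equation}
Given $\phi\in S$, let the inclined arrow $v\to z$ belonging to $e$ act by the
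sum of the $\phi^e_{JI}$ with $I\supset v$ and $J\supset z$. We obtain a
representation $V(\phi)$ of $Q_\ii$. It is nilpotent, since inclined arrows
increase the chord indexing a summand.

The map $\phi\mapsto V(\phi)$ is injective. Indeed, let $I=[r,s]<J=[r',s']$
cross, with colours $i\neq j$. Choose positions $r'\leq k<l\leq s$ with
$i_k=j$, $i_l=i$ and neither letter between them. The short chord $v$ ending at
$l$ and the short chord $z$ starting at $k$ then satisfy $v\subset I$,
$z\subset J$ and $v\to z$.

We now consider the Jacobian relations. An inclined arrow $z\to v$ belonging to
$e$ occurs in at most two terms of $W$, with opposite signs. The complementary
paths are $v\to\cdots\to v'\to z$ and $v\to z'\to\cdots\to z$. Here $v'$ has
the colour of $v$ and contains the left endpoint of $z$, while $z'$ has the
colour of $z$ and contains the right endpoint of $v$. If $I\supset v$ and
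$J\supset z$ cross with $I<J$, then $v'$ and $z'$ exist, $v'\subset I$ and
$z'\subset J$. So each of the two paths acts by the sum of the $\phi^e_{JI}$
over these pairs, and this sum is empty if one path is missing. Thus the
derivatives of $W$ with respect to inclined arrows vanish on $V(\phi)$.

Consequently, the differential of the function ${\rm tr}\,W$ at $V(\phi)$ is a
linear form on the space of horizontal representations. As ${\rm tr}\,W$ is
$G_\nu$-invariant, this form vanishes on the tangent space to the orbit of $V$.
So it lies in a fixed space of dimension $\dim{\rm Ext}^1(V,V)$, and it is zero
exactly when $V(\phi)$ is a $J_\ii$-module. The set of such $\phi$ contains
$0$, so it has dimension at least $\dim S-\dim{\rm Ext}^1(V,V)$. The orbit of
$V$ has dimension $\dim G_\nu-\dim{\rm End}(V)$. Adding these two numbers and
using~\eqref{count}, we obtain the lemma.
\end{proof}

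\subsection{}
We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\g$ be a symmetric Kac-Moody algebra and let $\ii$ be any reduced word.
\begin{enumerate}
\item[(i)] The cone $\li$ is tight if and only if $\mu(\ii)\leq1$.
\item[(ii)] The cone $\li$ is semi-tight if and only if $\mu(\ii)\leq2$. This
is also equivalent to the tightness of $F^{(a)}$ for all regular $a\in\li$.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions on $\mu(\ii)$ are necessary by Propositions~\ref{criterion}
and~\ref{necessary}. If $\mu(\ii)\leq1$, then ${\rm Rep}_\nu$ has finitely many
orbits by Lemma~\ref{tame}. Scalars act trivially, so
$\dim{\rm Rep}_\nu<\dim G_\nu$ for $\nu\neq0$. If $\mu(\ii)\leq2$, then $J_\ii$
is tame, so $\dim{\rm Rep}_\nu\leq\dim G_\nu$ by a result of de la
Pe\~na~\cite{delapena}. By Lemma~\ref{dimension}, $\ki$ is weakly positive in
the first case and weakly nonnegative in the second. All the assertions now
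follow from Proposition~\ref{criterion}.
\end{proof}

\begin{remark}\label{folding}
Let $\g$ be of type $B$, $C$, $F$ or $G$, with $d_i=1$ for short roots and
$d_i=r$ for long roots. Replacing the long part of the Dynkin diagram by $r$
copies of it gives a simply-laced diagram. Replacing each long letter of a
reduced word $\ii$ by its $r$ copies gives a reduced word $\tilde\ii$.
By~\eqref{omegaIJ}, the two chord forms have the shape
$$\ki=f(m_0)+r\,g(m_0,m_1),\qquad
\kappa_{\tilde\ii}=f(m_0)+\sum_{j=1}^rg(m_0,m_j),$$
where $m_0$ collects the chords whose colour is a short root. So each value of
$\ki$ is a value of $\kappa_{\tilde\ii}$, and each value of
$\kappa_{\tilde\ii}$ is an average of values of $\ki$. Hence $\li$ is tight,
resp.\ semi-tight, if and only if $\mu(\tilde\ii)\leq1$, resp.\
$\mu(\tilde\ii)\leq2$.
\end{remark}

\section{The dual canonical basis and a closed formula.}
\subsection{}
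We begin with some recollections. Feigin's map
$$\Phi:U^-\to{\mathcal T},\qquad\Phi(y)=\sum_{a\in\N^N}(y,F^{(a)})\,T^a,$$
is multiplicative on weight vectors up to powers of $q^{1/2}$. The span of the
$F^{(a)}$ is spanned by a subset $\B_w$ of $\B$~\cite{kashiwara}, which is all
of $\B$ if $w=w_0$. So the $\Phi(b^*)$, $b\in\B_w$, are linearly independent,
and the other $\Phi(b^*)$ are zero. Their coefficients are bar-invariant. For
$b\in\B_w$, the lexicographically largest exponent in $\Phi(b^*)$ is the string
$c_\ii(b)$ of $b$ in direction $\ii$.

Define
$$g_k=-\sum_{j\leq k}\langle s_{i_{j+1}}\cdots s_{i_k}\varpi_{i_k},
\alpha_{i_j}\rangle\,e_j,\qquad1\leq k\leq N.$$
These are the columns of the matrix $-C$ of~\cite[\S7]{cmm}. The computation of
its inverse in~\cite[\S\S7, 8]{cmm} is valid for any word. It shows that the
$g_k$ form a basis of $\Z^N$, and that the coordinate of $a$ on $g_k$ is
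$-\omega(I,a)$ if there is a short chord $I$ starting at $k$. The remaining
indices $k$ are called \emph{frozen}. Moreover, the coordinates of the short
chords in this basis are, up to a global sign, the columns of the exchange
matrix of $\ii$.

Let $A_q(w)$ be the quantum unipotent coordinate ring of $w$, and $\B^*(w)$ its
dual canonical basis. It is a quantum cluster algebra, whose initial cluster
consists of the flag minors of $\ii$~\cite{gls2}. We invert the frozen
variables, and allow them arbitrary exponents in cluster monomials. The quantum
twist automorphism and the quantum Chamber Ansatz give the following.

\begin{theorem}\cite{ko,oya}\label{twist}
There is an embedding of $A_q(w)$ in ${\mathcal T}$ which, up to powers of
$q^{1/2}$, sends the $k$th initial cluster variable to $T^{g_k}$. Up to such
powers and to Laurent monomials in the frozen variables, the image of
$\B^*(w)$ is the set of the $\Phi(b^*)$, $b\in\B_w$.
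\end{theorem}

In particular, $T^a$ is a cluster monomial for every $a\in\li$. For $w=w_0$,
this is a form of the realisation theorem of~\cite{cmm}.

By~\cite{kkko}, the elements of $\B^*(w)$, which include the cluster monomials,
are classes of simple modules over quiver Hecke algebras, the product being
induced by a convolution $\circ$. Two simple modules have an invariant
$\Lambda(L,M)\in\Z$ with the following properties~\cite[\S\S3.2, 4.1]{kkko}.
\begin{enumerate}
\item[(a)] $\Lambda(L,M)+\Lambda(M,L)\geq0$, and $\Lambda(L,L)=0$ if $L$ is
real.
\item[(b)] If $S$ is a composition factor of $M\circ M'$, then
$\Lambda(L,S)\leq\Lambda(L,M)+\Lambda(L,M')$, with equality if $M\circ M'$ is
simple. The same holds for $\Lambda(\cdot,L)$.
\item[(c)] If $L$ is real and $L\circ M$ has a composition factor $S$ with
$\Lambda(L,S)=\Lambda(L,M)$ and $\Lambda(S,L)=\Lambda(M,L)$, then $L\circ M$ is
simple.
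\end{enumerate}

\subsection{}
For cluster monomials, the next lemma is a form of the proper Laurent monomial
property of~\cite{cklp}.

\begin{lemma}\label{proper}
If the Laurent expansion of a real element of $\B^*(w)$ in some cluster
involves a cluster monomial of that cluster, then the element is this cluster
monomial, up to a power of $q^{1/2}$.
\end{lemma}
\begin{proof}
After multiplying by frozen variables, the element and the cluster monomial are
the classes of simple modules $L$ and $X$. Let $M$ be a cluster monomial of the
same cluster which clears the denominators of $L$. Then $[L][M]$ is a
combination of cluster monomials, so the simple module $S=X\circ M$ is a
composition factor of $L\circ M$. By (a) and (b),
$$\Lambda(L,X)+\Lambda(L,M)=\Lambda(L,S)\leq\Lambda(L,M).$$
Hence $\Lambda(L,X)\leq0$, and similarly $\Lambda(X,L)\leq0$. By (a), both are
zero. By (c), $L\circ M$ is simple. So $[L][M]=[X][M]$ up to a power of
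$q^{1/2}$, and we cancel $[M]$.
\end{proof}

\begin{corollary}\label{imaginary}
Let $a\in\li$, and let $b\in\B$ occur in $F^{(a)}$. If $b^*$ is real, then
$\Phi(b^*)=T^a$. So there is at most one such $b$; it has string $a$ and occurs
with coefficient $1$.
\end{corollary}
\begin{proof}
The cluster monomial $T^a$ occurs in $\Phi(b^*)$, which corresponds by
Theorem~\ref{twist} to a real element of $\B^*(w)$. Apply Lemma~\ref{proper};
the power of $q^{1/2}$ is trivial by bar-invariance.
\end{proof}

\begin{theorem}\label{equivalence}
Let $\g$ be symmetric and let $\ii$ be a reduced word for $w$. The following
are equivalent:
\begin{enumerate}
\item[(i)] $F^{(a)}\in\B$ for all $a\in\li$;
\item[(ii)] the cluster algebra $A_q(w)$ is of finite type;
\item[(iii)] every element of $\B^*(w)$ is real;
\item[(iv)] the Berenstein-Zelevinsky conjecture holds for $\B^*(w)$.
\end{enumerate}
\end{theorem}
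\begin{proof}
Theorem~\ref{main} gives the equivalence of (i) and (ii). In finite type the
cluster monomials span the cluster algebra (see~\cite{ghkk}), so every element
of $\B^*(w)$ is a cluster monomial, and (iii) holds. If (iii) holds, the proof
of Corollary~\ref{imaginary} applies to every $b$ occurring in $F^{(a)}\neq0$,
which gives (i). Finally, (iv) implies (iii) since each element commutes with
itself, and the converse is proved in~\cite[\S4.1]{kkko}.
\end{proof}

\subsection{}
Suppose that these conditions hold. To a green sequence
$\gamma_1,\ldots,\gamma_r$ from $\Delta_\ii$, with final basis $\Delta_r$, we
attach the cone
$${\mathcal L}(\gamma_1,\ldots,\gamma_r)=
\{a\in\Z^N\,:\,\omega(\gamma,a)\leq0\mbox{ for all }\gamma\in\Delta_r\}.$$
Let $[p]=(q^p-q^{-p})/(q-q^{-1})$ and
$\qbin pk=[p][p-1]\cdots[p-k+1]/[k]!$ for $p\in\Z$, $k\in\N$. We set
$F^{(a)}=0$ if $a$ has a negative entry.

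\begin{theorem}\label{formula}
Suppose that $\g$ is symmetric and that $\li$ is tight. Let $b\in\B_w$ and
$a=c_\ii(b)$. There is a green sequence with
$a\in{\mathcal L}(\gamma_1,\ldots,\gamma_r)$, and for any such sequence
$$b=\sum_{k_1,\ldots,k_r\geq0}\ \prod_{j=1}^r
\qbin{-\omega(\gamma_j,\;a+k_{j+1}\gamma_{j+1}+\cdots+k_r\gamma_r)}{k_j}\;
F^{(a+k_1\gamma_1+\cdots+k_r\gamma_r)}.$$
\end{theorem}
\begin{proof}
The $\gamma_j$ are nonzero nonnegative combinations of short chords, so only
finitely many terms are nonzero. Complete ${\mathcal T}$ with respect to the
$T^{-I}$, $I\in\Delta_\ii$, and let $\tau_\gamma$ be conjugation by
$\Psi(T^{-\gamma})$. The $q$-binomial theorem gives
\begin{equation}\label{tau}
\tau_\gamma^{\pm1}(T^{a'})=\sum_{k\geq0}\qbin{\pm\omega(\gamma,a')}{k}\,
T^{a'-k\gamma}.
\end{equation}
For $\omega(\gamma,a')=1$ we obtain $\tau_\gamma(T^{a'})=T^{a'}+T^{a'-\gamma}$,
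which is the exchange relation. This is the standard description of quantum
mutation~\cite{fg}: with $\tau=\tau_{\gamma_1}\cdots\tau_{\gamma_r}$, the
Laurent monomials in the cluster reached by the green sequence are the
$\tau(T^{a'})$, and its cluster monomials are those with
$a'\in{\mathcal L}(\gamma_1,\ldots,\gamma_r)$. The vector $a'$ is the
$g$-vector of such a cluster monomial, and determines it~\cite{ghkk}.
By~\eqref{tau}, it is also its lexicographically largest exponent.

In finite type, the $g$-vector cones form a finite complete fan, and a generic
segment from the initial cone to any other one gives a green sequence. As
$\Phi(b^*)$ is a cluster monomial with largest exponent $a$, the required
sequence exists, and $\Phi(b^*)=\tau(T^a)$ for any such sequence.

Let $x$ be the right hand side of the formula, and let $b'\in\B$.
By~\eqref{tau}, $(b'^*,x)$ is the coefficient of $T^a$ in
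$\tau^{-1}\Phi(b'^*)$. This is the coefficient of the cluster monomial
$\Phi(b^*)$ in the Laurent expansion of $\Phi(b'^*)$. By Lemma~\ref{proper} and
Theorem~\ref{equivalence}(iii), it is $\delta_{bb'}$. Hence $x=b$.
\end{proof}

For $w_0$ in type $A_4$ the cluster type is $D_6$, so the whole canonical basis
is given by $672$ formulae of this kind, one for each cluster. The empty green
sequence gives Lusztig's monomials.

\begin{example}
In type $A_2$, let $\ii=(1,2,1)$. The only chord is $\gamma=(1,0,-1)$, and
$\omega(\gamma,a)=a_1+a_3-a_2$. If this number $p$ is positive, the element of
$\B$ with string $a$ is
$$\sum_{k=0}^{a_3}(-1)^k\qbin{p+k-1}{k}F_1^{(a_1+k)}F_2^{(a_2)}F_1^{(a_3-k)}.$$
For $a=(1,1,1)$ we find $F_1F_2F_1-F_1^{(2)}F_2=F_2F_1^{(2)}$.

In type $G_2$, with $\alpha_1$ short, let $\ii=(1,2,1,2,1,2)$. The diagram
consisting of the chords $[1,3]$, $[2,4]$, $[3,5]$ has
$\ki=(1+3+1)+(1-3-3)=0$, and gives a symmetric matrix in ${\mathcal M}(a)$ for
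$a=v(\varpi_1)=(1,1,2,1,1,0)$. So $F_1F_2F_1^{(2)}F_2F_1$ is semi-tight but not
tight.

In type $A_6$, take $S_0=\{1,3,5\}$ and $(t_1,\ldots,t_6)=(2,2,4,2,3,1)$ in the
proof of Theorem~\ref{longest}. Then $\kappa=29+27-58=-2$, so
$F^{(v(p\rho))}$ is not semi-tight for large $p$.
\end{example}

\end{document}
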